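\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem*{rmk}{Remark}
\newtheorem*{exe}{Example}
\numberwithin{equation}{section}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Sh}{Sh}
\DeclareMathOperator{\dv}{div}
\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}\newcommand{\Pp}{\mathbb P}\newcommand{\Af}{\mathbb A_f}
\newcommand{\Qbar}{\overline{\mathbb Q}}
\newcommand{\cA}{\mathcal A}\newcommand{\cB}{\mathcal B}\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}\newcommand{\cK}{\mathcal K}
\newcommand{\fa}{\mathfrak a}\newcommand{\fb}{\mathfrak b}
\newcommand{\fc}{\mathfrak c}\newcommand{\fz}{\mathfrak z}
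\newcommand{\ad}{\mathrm{ad}}\newcommand{\sco}{\mathrm{sc}}
\newcommand{\pr}[2]{\langle #1,#2\rangle}

\begin{document}
\title{On the values of modular functions on an isogeny class}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Sigma$ be the isogeny class of an abelian variety over $\Qbar$ satisfying the Mumford--Tate conjecture. We prove that any rational function on the moduli space takes only finitely many values of bounded height on $\Sigma$. Hence the image of $\Sigma$ under a rational map to a semiabelian variety contains only finitely many points within bounded height of a subgroup of finite rank. This extends Baldi's theorem on maps from modular curves to all dimensions, with bounded height in place of small height. The main step is an analogue, for isogeny classes, of the bound of Bugeaud, Corvaja and Zannier on greatest common divisors.
\end{abstract}
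\maketitle

\section{Introduction}
Let $A/\Qbar$ be a semiabelian variety with a canonical height $\hat h$, and let $\Gamma\leq A(\Qbar)$ be a subgroup of finite rank. For $\epsilon\geq 0$ put
\[
\Gamma_\epsilon:=\{\gamma+a \ :\ \gamma\in\Gamma,\ a\in A(\Qbar),\ \hat h(a)\leq\epsilon\}.
\]
A.~Buium and B.~Poonen \cite{BP} showed that a modular parametrisation of an elliptic curve sends only finitely many CM points into $\Gamma_\epsilon$ when $\epsilon$ is small. They conjectured an analogue for isogeny classes, which G.~Baldi proved. For morphisms his result is the following.

\begin{thm}[Baldi \cite{Bal}]\label{baldi}
Let $\Psi:X_1(N)\to A$ be a non-constant morphism to an elliptic curve over $\Qbar$, and let $\Sigma\subset X_1(N)(\Qbar)$ be an isogeny class. Then $\Psi(\Sigma)\cap\Gamma_\epsilon$ is finite for some $\epsilon>0$.
\end{thm}

In the last section of \cite{Bal} an \emph{Andr\'e--Pink--Mordell--Lang--Bogomolov conjecture} is proposed in higher dimension. This raises two questions.
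\begin{enumerate}
\item Does Theorem \ref{baldi} hold for isogeny classes of abelian varieties of any dimension?
\item Does $\epsilon$ have to be small?
\end{enumerate}

Let $\cA$ be the moduli space over $\Qbar$ of principally polarised abelian varieties of dimension $g$, with a symplectic level structure of level at least $3$. Fix $B\in\cA(\Qbar)$. Its \emph{isogeny class} $\Sigma\subset\cA(\Qbar)$ consists of the points whose abelian variety is isogenous to $B$. The isogenies have arbitrary degree and need not respect polarisations.

\begin{thm}\label{bp}
Suppose that $B$ satisfies the Mumford--Tate conjecture. Let $U\subset\cA$ be a locally closed subvariety and $\Psi:U\to A$ a morphism to a semiabelian variety, both over $\Qbar$. Then $\Psi(U\cap\Sigma)\cap\Gamma_\epsilon$ is finite for \emph{every} $\epsilon\geq0$.
\end{thm}

We deduce this from a Northcott property in which the target has no group structure.

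\begin{thm}\label{north}
Suppose that $B$ satisfies the Mumford--Tate conjecture. Let $U\subset\cA$ be a locally closed subvariety and $\Psi:U\to\Pp^k$ a morphism, both over $\Qbar$. Then $\Psi(U\cap\Sigma)$ has only finitely many points of height below any given bound.
\end{thm}

\begin{rmk}
The Mumford--Tate conjecture is known when $g\leq3$, when $B$ has complex multiplication, when $B$ is simple of prime dimension, and when $\End B=\Z$ and $g$ is odd. It is also stable under products; see \cite{Com,Pin} and the references there. In all these cases our theorems are unconditional.
\end{rmk}

\begin{exe}
Let $J\subset\Qbar$ be the set of $j$-invariants of the elliptic curves in finitely many isogeny classes, and let $f\in\Qbar(X_1,\dots,X_g)$. Among the numbers $f(j_1,\dots,j_g)$ with $j_i\in J$, only finitely many have height below a given bound.
\end{exe}

On a curve, the height of $\Psi(s)$ is comparable with the height $h(s)$ of $s$. In higher dimension $\Psi$ has a locus of indeterminacy $Z$ in the Baily--Borel compactification $\cA^*$. The height of $\Psi(s)$ is then reduced by the height $h_Z(s)$ relative to $Z$, which is a logarithmic greatest common divisor \cite{Sil}. Our main task is to show that this loss is negligible.

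\begin{thm}\label{gcd}
Suppose that $B$ satisfies the Mumford--Tate conjecture. Let $S\subset\cA$ be a closed irreducible subvariety of positive dimension, and $Z$ a closed subscheme of codimension at least two in its closure $S^*\subset\cA^*$, both over $\Qbar$. For every $\epsilon>0$, the points $s\in(S\setminus Z)\cap\Sigma$ with $h_Z(s)>\epsilon\,h(s)$ are not Zariski dense in $S$.
\end{thm}

\begin{proof}[Strategy of the proof]
Let $(s_n)$ be a generic sequence of exceptions. The essential case is that of isogenies of large prime degree. Deform $B$ along the Shimura variety $T$ of its Mumford--Tate group. Then $s_n$ sweeps out a finite cover $W_n$ of $T$, whose fibre over $B$ consists of Galois conjugates of $s_n$. Three facts lead to a contradiction.
\begin{itemize}
\item The $W_n$ are stable under Hecke operators at a fixed prime. By equidistribution, this makes greatest common divisors negligible at the generic point of $W_n$.
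\item The same operators reproduce the exceptional fibre above a Zariski dense subset of $T$. So we can cut out a curve in $W_n$ having many exceptional fibres compared with its degree.
\item Blow up the corresponding translates of $Z$. On this curve, the exceptional divisor has small arithmetic self-intersection, because its centre has codimension three. The Hodge index theorem shows that the self-intersection is large.\qedhere
\end{itemize}
\end{proof}

\subsection{Related work}
The Zariski closures of subsets of $\Sigma$ were determined by Richard and Yafaev \cite{RY1,RY2}, after work of Pink and Orr, and we use their theorem. Statements with $\Gamma$ in place of $\Gamma_\epsilon$ belong to Pink's conjecture for mixed Shimura varieties; see \cite{Dil,RY3}.

The growth of $h(s)$ itself was studied by Szpiro and Ullmo \cite{SU} for elliptic curves, and by Autissier \cite{Aut} on average. Mocz conjectured that $h$ has the Northcott property on $\Sigma$, and Kisin and Mocz have announced a proof under the Mumford--Tate conjecture. This is the case of Theorem \ref{north} in which $\Psi$ is the Baily--Borel embedding. We need it in a quantitative form (Proposition \ref{height}), for which we include a proof and claim no novelty.

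The model for Theorem \ref{gcd} is the bound for $\gcd(a^n-1,b^n-1)$ in \cite{BCZ}. Campagna and Dill \cite{CD} studied its analogue for singular moduli, and \cite{CDW} treats such bounds in tori as arithmetic unlikely intersections. Our proof does not use the Subspace Theorem. The idea of exploiting Galois elements that act as Hecke operators goes back to Edixhoven and Yafaev. Our limits of normalised heights are in the spirit of the globally valued fields of Ben Yaacov and Hrushovski.

\subsection{Organisation of paper}
Section \ref{prelim} collects what we need about heights, isogeny classes and Hecke translates. Theorems \ref{gcd} and \ref{north} are proved in Section \ref{main}. In Section \ref{last} we deduce Theorem \ref{bp} and explain which part of Baldi's conjecture is not covered.

\section{Notations}
\begin{itemize}
\item We fix $\Qbar\subset\C$. We write $Y^*$ for the Baily--Borel compactification of a connected Shimura variety $Y$. The Hodge line bundle on $\cA^*$ is $\omega$, and $h\geq1$ is an associated Weil height.
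\item A \emph{divisor over} a variety $Y$ is a $\Q$-Cartier divisor on a normal projective birational model of $Y$. We identify it with its pullbacks to higher models and to finite covers. We write $L\succeq L'$ if $L-L'$ is $\Q$-linearly equivalent to an effective divisor.
\item An ideal sheaf $\fa\ne0$ defines a divisor $E_\fa$ on its blow-up. If $\fa$ is the ideal of $Z$, then $h_Z=h_{E_\fa}$. We call $\fa$ \emph{thin} if its zero locus has codimension at least two. A non-constant rational function $f$ defines the semiample divisor $L_f=f^*(\infty)$.
\item A sequence of points or subvarieties is \emph{generic} if each proper closed subset contains only finitely many of its terms.
\item Sums $\sum_v$ over the places of a number field are weighted as for absolute heights. The symbol $(c_v)$ denotes a family of non-negative numbers, indexed by the places of a fixed number field and almost all zero. It may change from line to line.
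\item For a reductive group $G$, we write $G^{\ad}$ for its adjoint group and $G^{\sco}$ for the simply connected cover of its derived group.
\end{itemize}

\section{Preliminaries}\label{prelim}
\subsection{Arithmetic intersection numbers}
We use the adelic metrics of \cite{Zha}. A semiample divisor is given a metric pulled back from the standard metric on a projective space, and any other divisor is given some integrable metric. For a subvariety $W$ of dimension $r$ of a fixed projective variety, $[L_0\cdots L_r]_W$ denotes the arithmetic intersection number. We recall four facts.
\begin{enumerate}
\item[(I1)] Changing the metrics changes $[L_0\cdots L_r]_W$ by $O(\deg W)$.
\item[(I2)] If $L_1,\dots,L_r$ are semiample and $D$ is effective and does not contain $W$, then
\[
[D\,L_1\cdots L_r]_W\geq[L_1\cdots L_r]_{D\cdot W}-O(\deg W)\geq-O(\deg W).
\]
The constants are uniform for hyperplane sections $D$ of bounded height.
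\item[(I3)] If $L$ is semiample and big on $W$, the essential minimum of $h_L$ on $W$ is at least $[L^{r+1}]_W/((r+1)L^r\cdot W)$ \cite[Theorem 1.10]{Zha}.
\item[(I4)] On an irreducible curve the pairing is negative semidefinite on divisors of degree zero. This is the Hodge index theorem of Faltings and Hriljac; see \cite{YZ}.
\end{enumerate}

\subsection{Galois action and heights in an isogeny class}
From now on $B$ satisfies the Mumford--Tate conjecture. Put $V_\Z=H_1(B,\Z)$ and $V=V_\Z\otimes\Q$. Let $x_0$ be the Hodge structure on $V$, let $M$ be its Mumford--Tate group, and put $\cD_M=M(\R)^+x_0$.

Let $K$ be a sufficiently large number field of definition of $B$. The action on torsion points gives $\rho:\Gal(\Qbar/K)\to M(\Af)$, and $\sigma[x_0,1]=[x_0,\rho(\sigma)]$ in the canonical model of $\Sh(M)$. We use the conjecture through the following consequence, for which see \cite{CM} together with Serre's independence theorem \cite{Ser}.

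\begin{thm}\label{galois}
The image $\Pi$ of $\rho$ contains an open subgroup of $M(\Q_\ell)$ for each prime $\ell$. It also contains the image of a compact open subgroup of $M^{\sco}(\Af)$.
\end{thm}

For $s\in\Sigma$, let $N(s)$ be the least degree of an isogeny from $B$ to the abelian variety of $s$.

\begin{prop}\label{height}
We have $h(s)\asymp1+\log N(s)$ for $s\in\Sigma$. In particular $\Sigma$ has only finitely many points of height below any given bound.
\end{prop}

\begin{proof}
The second claim follows from the first, since a bound for $N(s)$ bounds the degree of $s$. The abelian variety $B'$ of $s$ corresponds to a lattice $V'_\Z\supset V_\Z$ of index $N=N(s)$. By \cite{Fal}, its stable Faltings height satisfies $h_F(B')=h(s)+O(\log 2h(s))$ and $h_F(B')\leq h_F(B)+\frac12\log N$. It remains to bound $h_F(B')$ from below.

For $\ell\mid N$, the two lattices define norms $\|\cdot\|$ and $\|\cdot\|'$ on $V\otimes\C_\ell$, on its exterior powers and on its endomorphisms. For $0\neq\xi\in\bigwedge^gV\otimes\C_\ell$ put
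\[
b(\xi)=-\tfrac12\log|N|_\ell+\log(\|\xi\|'/\|\xi\|).
\]
An embedding $\iota:\Qbar\to\C_\ell$ gives the Hodge--Tate subspace $\Lie B\otimes\C_\ell(1)\subset V\otimes\C_\ell$. Let $\xi_\iota$ generate its determinant. The cohomology of the integral Hodge--Tate sequence of an $\ell$-divisible group is killed by $\ell^{2/(\ell-1)}$ \cite[Th\'eor\`eme II.1.1]{Far}. Apply this to the Raynaud extensions of $B$ and $B'$. The norms of $\xi_\iota$ defined by their Lie algebras then agree with $\|\xi_\iota\|$ and $\|\xi_\iota\|'$ up to factors $\ell^{O(1/\ell)}$. So Faltings' isogeny formula \cite[Lemma 5]{Fal} reads
\begin{equation}\label{faltings}
h_F(B')-h_F(B)=\sum_{\ell\mid N}\Big(\operatorname*{mean}_\iota b(\xi_\iota)+O\big(\tfrac{\log\ell}{\ell}\big)\Big).
\end{equation}

Consider the $M$-conjugacy class of the Hodge projector on $V_\C$, together with its finitely many Galois conjugates. For such a class $\fc$, the determinants of the images of its members form the cone over a flag variety of $M$. Let $\beta(\fc)$ be the supremum of $b$ on the $\C_\ell$-points of this cone. By \cite{Bla}, each $\xi_\iota$ lies in one of these cones, and every class occurs equally often as $\iota|_K$ varies. Changing $\iota$ with $\iota|_K$ fixed moves $\xi_\iota$ by $\Pi$. We claim that, for $\xi=\xi_\iota$ in the cone of $\fc$,
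\begin{equation}\label{remez}
\int_\Pi b(u\xi)\,du\geq\beta(\fc)-O\big(\tfrac{\log\ell}{\ell}\big).
\end{equation}

Since $M^{\sco}$ is unirational, there is a dominant rational map $m:\mathbb A^k\dashrightarrow M^{\sco}$ over $\Q$ with $m(0)=1$. Let $Q$ be a common denominator for $m$, with $Q(0)\neq 0$, and normalise $\|\xi\|=1$. For a linear form $\varphi$, the polynomial $P(x)=Q(x)^g\varphi(m(x)\xi)$ has bounded degree. Suppose $\ell$ is large. Then $m$ is dominant modulo $\ell$, so the Gauss norm $\|P\|$ is the supremum of $|\varphi|$ on the unit vectors of the cone. Moreover $m$ maps $\{x\in\Z_\ell^k:|Q(x)|=1\}$, a set of measure at least $\frac12$, into $\Pi$. Factoring one variable at a time gives
\[
\int_{\Z_\ell^k}\log\big(\|P\|/|P(x)|\big)\,dx=O\big(\tfrac{\log\ell}{\ell}\big),
\]
and the integrand is non-negative. Now $\|\cdot\|'$ is a maximum of absolute values of linear forms. Applying the estimate to their $\Pi$-translates and averaging gives \eqref{remez}. For each of the finitely many other $\ell$, use a small ball around $0$ and the equivalence of norms in finite dimension.

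The set of classes is stable under $\varpi\mapsto1-\varpi$, by complex conjugation. Let $\xi$ and $\bar\xi$ generate the determinants of the image and the kernel of $\varpi\in\fc(\Qbar)$. By Cramer's rule,
\[
\beta(\fc)+\beta(1-\fc)\geq b(\xi)+b(\bar\xi)
=\log\frac{\|\xi\|'\|\bar\xi\|'}{\|\xi\wedge\bar\xi\|'}-\log\frac{\|\xi\|\|\bar\xi\|}{\|\xi\wedge\bar\xi\|}
\geq\log\|\varpi\|'-c_\ell\geq-c_\ell .
\]
Let $\mathcal E\subset\End V$ be the algebra spanned by $M$, and put $\mathcal O=\mathcal E\cap\End V_\Z$. By the definition of $M$, finitely many of the projectors $\varpi$ generate $\mathcal E\otimes\Qbar$. Hence \eqref{faltings} and \eqref{remez} give, for some $c>0$,
\[
h_F(B')\geq c\log[\mathcal OV'_\Z:V'_\Z]-O(1+\log\log 3N).
\]
The lattice $\mathcal OV'_\Z$ is Galois stable, so it defines one of finitely many abelian varieties \cite{Fal}. By minimality, $N\ll[\mathcal OV'_\Z:V'_\Z]^{2g}$, and the result follows.
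\end{proof}

\subsection{Generic sequences in an isogeny class}\label{sequences}
The set $\Sigma$ lies in the generalised Hecke orbit of $B$, so the following is a case of the main theorem of \cite{RY2}.

\begin{thm}[Richard--Yafaev]\label{apz}
The irreducible components of the Zariski closure of a subset of $\Sigma$ are weakly special.
\end{thm}

Let $(s_n)$ be a sequence in $\Sigma$ which is generic in an irreducible subvariety $S$ of positive dimension. Then $S$ is the image of an orbit $\cD_S$ of $G_S(\R)^+$ in Siegel space. Here $G_S$ is a connected semisimple normal subgroup of the generic Mumford--Tate group $G$ of $S$. For a small congruence subgroup $\Lambda_S\subset G_S^{\sco}(\Q)$, the variety $\tilde S=\Lambda_S\backslash\cD_S$ is finite over $S$. We always take such subgroups to be products over the $\Q$-simple factors, so that $\tilde S$ is a product of \emph{factors}. Let $\omega_S$ be the pullback of $\omega$ to $\tilde S^*$; it is ample.

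Lift $s_n$ to $x_n\in\cD_S$, with image $y_n\in\tilde S$. An isogeny gives a homomorphism $\phi_n:M\to G$ over $\Q$ with $\phi_n\circ x_0=x_n$. These fall into finitely many $G(\Qbar)$-conjugacy classes \cite[Theorem 2.4]{RY1}. Passing to a subsequence, we assume that they are all conjugate.

\begin{lem}\label{slices}
Write $\tilde S=S_1\times S_2$, where $S_1$ and $S_2$ are products of factors, and $y_n=(y_n',y_n'')$. Then the image of $(y_1',y_n'')$ in $\cA$ belongs to $\Sigma$.
\end{lem}
\begin{proof}
Write $\phi_n=\operatorname{Int}(a_1a_2)\circ\phi_1$, where $a_1$ lies in the normal subgroup corresponding to $S_1$ and $a_2$ centralises that subgroup. Put $\phi=\operatorname{Int}(a_2)\circ\phi_1$. On each simple factor of $G^{\ad}$, and on $G^{\mathrm{ab}}$, it agrees with $\phi_1$ or with $\phi_n$. Since $G\to G^{\ad}\times G^{\mathrm{ab}}$ is an isogeny and $M$ is connected, $\phi$ is defined over $\Q$ and $\phi\circ x_0$ lifts $(y_1',y_n'')$. The representations $\phi$ and $\phi_1$ of $M$ are isomorphic over $\Qbar$, hence over $\Q$. This gives the isogeny.
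\end{proof}

\subsection{Equidistribution of Hecke translates}
Let $Y=Y_1\times P$ be a product of connected Shimura varieties of neat level, where $P$ may be a point. Let $\omega_Y=\omega_{Y_1}+\omega_P$ be an ample automorphic $\Q$-line bundle on $Y^*$. Write $Y_1=\Lambda\backslash\cD$, with adjoint group $G_1$.

An element $g\in G_1(\Q)^+$ defines a finite map from a finite cover of $Y$ to $Y$, trivial on $P$. We write $g^*$ for the pullback, and note that $g^*\omega_Y\sim\omega_Y$. Call a sequence $(g_j)$ \emph{divergent} if, on each factor of $Y_1$, the degree of the Hecke operator of $g_ig_j^{-1}$ tends to infinity with $|i-j|$. There are only finitely many Hecke operators of bounded degree \cite[\S7.2]{CK}. So it suffices that each component of $g_ig_j^{-1}$ tends to infinity $p$-adically, for some prime $p$.

Hecke points of growing degree equidistribute in $\Lambda\backslash G_1(\R)^+$ \cite{EO}. Thus, for $(g_j)$ divergent and $\varphi$ continuous with compact support, the covariance of $g_i^*\varphi$ and $g_j^*\varphi$ tends to $0$ as $|i-j|\to\infty$. Computing the variance and using density, we obtain for every integrable $\varphi$
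\begin{equation}\label{ergodic}
\frac1k\sum_{j\leq k}g_j^*\varphi\longrightarrow\int\varphi\qquad\text{in }L^1.
\end{equation}
Here we use the invariant probability measure on the inverse limit of the covers.

\begin{prop}\label{spread}
Let $(g_j)$ be divergent.
\begin{enumerate}
\item For every thin ideal $\fz$ on $Y^*$ there is a thin ideal $\fz'$ on $P^*$ such that, for each $\eta>0$ and some $k$,
\[
\frac1k\sum_{j\leq k}g_j^*E_\fz\preceq E_{\fz'}+\eta\,\omega_Y .
\]
\item Let $Y_0$ be a product of factors of $Y_1$, and let $f$ be a rational function on $Y$ which is non-constant along each of them. Then $\omega_{Y_0}\preceq c\sum_{j\leq k}g_j^*L_f$ for some $c$ and $k$.
\end{enumerate}
\end{prop}

\begin{proof}
Write the invariant Chern form of $\omega_{Y_1}$ as $\kappa=\sum\kappa_\sigma$, according to the irreducible factors of $\cD$. By \cite{Mum}, $\kappa_\sigma$ is the Chern form of a good metric on a $\Q$-line bundle $\omega_\sigma$ on a smooth toroidal compactification. Intersection numbers of the $\omega_\sigma$ with subvarieties meeting the interior are therefore given by integration. The $\omega_\sigma$ are nef, since their curvature currents are positive with zero Lelong numbers.

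Let $\theta$ be the pullback of the Fubini--Study form by a rational map from $Y$ to a projective space. It is integrable, by Crofton's formula. View it as a function on $\Lambda\backslash G_1(\R)^+\times P$ with values in Hermitian forms on $T_o\cD\oplus TP$, for a base point $o\in\cD$. By \eqref{ergodic}, a subsequence of the forms $\frac1k\sum g_j^*\theta$ converges almost everywhere to the mean $\bar\theta$ of $\theta$ over the first variable. This mean is invariant under the stabiliser of $o$. Hence
\[
\bar\theta=\sum_\sigma a_\sigma\kappa_\sigma+\theta_P,
\]
where the $a_\sigma$ are functions on $P$, and $\theta_P$ is the mean of the forms $\theta_y=\theta|_{\{y\}\times P}$ for $y\in Y_1$.

We first prove (2), using the map $f$. In a factor of $Y_0$, the leaves of each irreducible factor of the domain are dense. So $a_\sigma>0$ almost everywhere for every $\sigma$ belonging to $Y_0$. At a general point, the common kernel of the differentials $d(g_j^*f)$ is cut out by finitely many of them, say those with $j\leq k$. The form $\bar\theta$ vanishes on this kernel, which therefore projects to zero in $TY_0$. So the rational functions on $Y_0$ are algebraic over $\Qbar(g_1^*f,\dots,g_k^*f)$, and (2) follows.

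For (1), choose $m$ such that $\fz\otimes\omega_Y^m$ is globally generated and $L=m\omega_Y-E_\fz$ is big. Use the map given by all its sections. Let $\fz'$ be the ideal generated by their restrictions to the fibres $\{y\}\times P^*$. It is thin, and $L'=m\omega_Y-E_{\fz'}$ is semiample with $L'\succeq g_j^*L$. We claim that $\int_Y\bar\theta^{\,d}=L'^{\,d}$, where $d=\dim Y$.

First we show that $a_\sigma=m$. On a general fibre $Y_1^*\times\{z\}$ the ideal $\fz$ is thin. Let $D$ be a general member of our linear system on this fibre, and let $\mu$ be a monomial of degree $\dim Y_1-1$ in the $\kappa_\sigma$. On the toroidal compactification, $m\omega_{Y_1}-\overline D$ is equivalent to an effective boundary divisor which is contracted in $Y_1^*$. So $\int_D\mu\leq m\int_{Y_1}\kappa\wedge\mu$ by nefness, and equality holds with $\kappa^{\dim Y_1-1}$ in place of $\mu$. Hence equality holds for every $\mu$, and Crofton's formula gives $a_\sigma=m$.

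Next let $q=\dim P$ and work on a resolution of $\fz'$. The members of the linear systems on the fibres $\{y\}\times P^*$ form an irreducible family of divisors with no common point. For general $y$, the base locus of the corresponding system has codimension at least two, so it is missed by the intersection of $q-1$ general members of the family. Hence
\[
\int\theta_{y_1}\wedge\dots\wedge\theta_{y_q}=(m\omega_P-E_{\fz'})^q
\]
for general $y_1,\dots,y_q$. Averaging gives the same value for $\int\theta_P^q$, and the claim follows.

Put $\alpha_k=\frac1k\sum g_j^*L$ and normalise intersection numbers by the degree of the cover. Then $\alpha_k^d=\int(\frac1k\sum g_j^*\theta)^d$, so $\limsup\alpha_k^d\geq L'^{\,d}$ by Fatou's lemma. By Diskant's inequality \cite[Theorem F]{BFJ}, if $\alpha\preceq\alpha'$ are nef and big and $\alpha^d/\alpha'^{\,d}$ is close enough to $1$ in terms of $d$ and $\eta$, then $\alpha\succeq(1-\eta)\alpha'$. So $\alpha_k\succeq(1-\eta)L'$ for some $k$. This gives (1), with $m\eta$ in place of $\eta$.
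\end{proof}

\section{Main results}\label{main}
We keep the notation of Section \ref{sequences} and put $h_n=h(s_n)$, which tends to infinity. We enlarge $K$ so that $S$, and the subscheme $Z$ or the function $f$ under study, are defined over $K$. Fix a non-principal ultrafilter on the indices. Limits in $n$, and the words ``almost all $n$'', refer to it.

\subsection{Special subvarieties through the points}
The composites of the $\phi_n$ with $G\to G/G_S$ agree on $x_0$, so they coincide. Put $G'=M\times_{G/G_S}G$ and $\Phi_n=(\mathrm{id},\phi_n):M\to G'$. Then $G'^{\,\sco}=M^{\sco}\times G_S^{\sco}$, with domain $\cD_M\times\cD_S$. On $M^{\sco}$ and on $\cD_M$ we write $\Phi_n=(\mathrm{id},\psi_n)$, so that $\psi_n(x_0)=x_n$.

Choose a small compact open subgroup $\cK=\cK_T\times\cK_S$ of $G'^{\,\sco}(\Af)$ which is a product over the primes and the factors. By Theorem \ref{galois} we may assume that $\cK_T$ maps into $\Pi$. Let $\Lambda=\Lambda_T\times\Lambda_S$ be the corresponding arithmetic group, and put
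\[
T=\Lambda_T\backslash\cD_M,\qquad X=T\times\tilde S,\qquad W_n=\Phi_n^{-1}(\Lambda)\backslash\cD_M,\qquad r=\dim T.
\]
The variety $T$ carries an abelian scheme $\cB$ with fibre $B$ at $t_0=[x_0]$, whose Hodge bundle $\omega_T$ is ample on $T^*$. The projection $G'\to G$ gives $j:X\to\cA$, and $X^*\to T^*\times\cA^*$ is finite. The variety $W_n$ is finite \'etale over $T$, and we view it as a cycle on $X^*$. If $w\in W_n$ lies over $t$, then $j(w)$ is the quotient of $\cB_t$ by a subgroup of order $N(s_n)$. For a smaller level $\Lambda'\subset\Lambda$ we write $X'$ and $W_n'$.

\begin{lem}\label{wn}
\begin{enumerate}
\item The map $j$ sends the fibre of $W_n$ over $t_0$ into $\Gal(\Qbar/K)\,s_n$.
\item The sequence $(W_n)$ is generic in $X$.
\item Put $d_n=\omega_T^r\cdot W_n$ and $\Omega=\omega_T+\omega_S$. Then $\Omega^r\cdot W_n\ll d_n$ and $[\Omega^{r+1}]_{W_n}\ll d_nh_n$.
\end{enumerate}
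\end{lem}
\begin{proof}
(1) For $\gamma\in\Lambda_T$ we have $j([\gamma x_0])=[x_n,\phi_n(\gamma^{-1})]$, and $\gamma^{-1}$ maps into $\Pi$.

(2) Expand the equation of a hypersurface in local parameters at $t_0$, and let $\sum_{|\alpha|=m}t^\alpha F_\alpha(y)$ be its lowest term. On the branch of $W_n$ through $(t_0,y_n)$, the equation begins with $\sum t^\alpha F_\alpha(y_n)$. This is non-zero for large $n$.

(3) Degrees are integrals of invariant forms, and the maps $\psi_n$ are uniformly Lipschitz by the Schwarz lemma. This gives the first bound. By Faltings' inequality and Proposition \ref{height}, a point of $W_n$ over $t$ has height $O(h_n+h(t))$. So the essential minimum is $O(h_n)$, and (I3) gives the second bound.
\end{proof}

For a divisor $L$ over $X'$ we define its \emph{generic height}
\[
\nu(L)=\lim_n\frac{[L\,\omega_T^r]_{W_n'}}{(\omega_T^r\cdot W_n')\,h_n}.
\]
By Lemma \ref{wn}, (I1) and (I2), it is finite, independent of the metrics and of the level, and non-negative if $L\succeq0$. If $r=0$ it is simply $\lim h_L(y_n)/h_n$.

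\subsection{Hecke symmetries}
Choose a special point $x\in\cD_M$, factoring through a maximal torus of $M$. Fix a prime $p$ which splits completely in the splitting field of this torus. We are in the \emph{bounded case} if the differentials $d\phi_n$ are $p$-adically bounded along the ultrafilter, and in the \emph{unbounded case} otherwise.

The conjugacy class of a homomorphism between reductive groups is closed in the space of linear maps between their Lie algebras. So in the bounded case the $\Phi_n$ converge to a homomorphism $\Phi_\infty$ over $\Q_p$, and the $\psi_n$ converge to some $\psi_\infty$.

\begin{lem}\label{sym}
Let $K'$ be a sufficiently large number field.
\begin{enumerate}
\item In the bounded case, for every level there is a divergent sequence $(g_k)$ for $X'$ with the following property. For each $k$ and almost all $n$, the image of $g_k\Phi_n(\cD_M)$ in $X'$ is conjugate over $K'$ to that of $W_n'$.
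\item In the unbounded case, there are a decomposition $\tilde S=Y_1\times P$ with $\dim Y_1>0$ and a divergent sequence $(g_k)$ for $Y_1$ with the following property. For each $k$ and almost all $n$, the image of $g_kx_n$ in $\tilde S$ is conjugate over $K'$ to $y_n$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) The variety $X'$ is finite over the neutral component $X_0$ of some $\Sh_{\cK_0}(G'^{\,\ad})$, by a map defined over $K'$. Let $\mu$ be the Hodge cocharacter of $x$, viewed over $\Q_p$. The reciprocity law gives a Galois element $\sigma$ with $\sigma[x,1]=[x,\mu(p)]$. Replacing $\sigma$ by a power, we get $\sigma\in\Gal(\Qbar/K')$ with $\sigma[x,1]=[x,\gamma]$, where $\gamma=\mu(p)^a$ and $a\geq1$. At every level, $\sigma^k$ sends the component $[\cD_M,1]$ of $\Sh(M)$ to $[\cD_M,\gamma^k]$.

So $\sigma^k$ sends $[\Phi_n\cD_M,1]\subset X_0$ to $[\Phi_n\cD_M,\Phi_n(\gamma)^k]$. For almost all $n$ this equals $[\Phi_n\cD_M,\Phi_\infty(\gamma)^k]$. Since $\sigma$ preserves $X_0$, there is $g_k\in G'^{\,\ad}(\Q)^+\cap\cK_0\Phi_\infty(\gamma)^{-k}$, and it has the required property in $X_0$. Multiplying $g_k$ on the left by one of finitely many elements of $G'^{\,\ad}(\Q)^+\cap\cK_0$, we obtain the property in $X'$.

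On the Lie algebra of each $\Q$-simple factor, $\Phi_n(\gamma)$ has the eigenvalues $p^{\pm a}$, and so does $\Phi_\infty(\gamma)$. As $g_ig_j^{-1}\in\cK_0\Phi_\infty(\gamma)^{j-i}\cK_0$, the sequence is divergent.

(2) Choose $\xi\in\Lie M$ and integers $a_n\to\infty$ such that $p^{a_n}d\phi_n(\xi)$ converges $p$-adically to some $R\neq0$. The characteristic polynomial of $d\phi_n(\xi)$ and its image in $\Lie(G/G_S)$ do not depend on $n$. So $R$ is nilpotent and lies in $\Lie G_S\otimes\Q_p$. Let $Y_1$ be the product of the factors on which $R$ is non-zero.

For fixed $k$ and almost all $n$, Theorem \ref{galois} gives $\sigma\in\Gal(\Qbar/K')$ with $\rho(\sigma)=\exp(p^{a_n-k}\xi)\in M(\Q_p)$. By the Cayley--Hamilton theorem, $\phi_n(\rho(\sigma))$ converges to $\exp(p^{-k}R)$. So at a fixed level of $\Sh(G_S^{\ad})$, the element $\sigma$ sends $[x_n,1]$ to $[x_n,\exp(p^{-k}R)]$. In particular it fixes the image of the $P$-coordinate of $y_n$, and a bounded power of $\sigma$ fixes this coordinate itself. Passing to this power multiplies $R$ by a fixed positive integer. We conclude as in (1).
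\end{proof}

\begin{prop}\label{generic}
In the bounded case, $\nu(E_\fz)=0$ for every thin ideal $\fz$ on $X'^*$. If $f\in\Qbar(\tilde S)$ is non-constant along every factor, then $\nu(\omega_S)\leq c\,\nu(L_f)$ for some $c$.
\end{prop}
\begin{proof}
Arithmetic intersection numbers are Galois invariant, and $g_k^*\omega_T\sim\omega_T$. So Lemma \ref{sym}(1) gives $\nu(g_k^*L)=\nu(L)$ for $L$ defined over $K'$. Now apply Proposition \ref{spread} with $Y_1=X'$ and $P$ a point.
\end{proof}

We have to pass from the generic point of $T$ to the point $t_0$. \emph{Until Section \ref{proofs} we are in the bounded case, with $r\geq1$.}

\begin{lem}\label{points}
There is a Zariski dense set $\mathcal T\subset T(\Qbar)$, containing $t_0$, with the following property. For each finite subset of $\mathcal T$ there is a level $X'=T'\times S'$ such that, for each $a\in T'$ above this subset, some element of $G'^{\,\sco}(\Q)$ induces a map $\pi_a:X'\to X$ sending $\{a\}\times S'$ to $\{t_0\}\times\tilde S$. For almost all $n$, $\pi_a$ lifts to an \'etale map $W_n'\to W_n$ of degree at most $\deg\pi_a$.
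\end{lem}
\begin{proof}
Let $\mathcal T$ consist of the points $[\beta x_0]$, where $\beta\in M^{\sco}(\Q)$ lies in $\cK_T$ away from $p$. It is dense by strong approximation, since $M$ is split at $p$. For such a $\beta$, strong approximation gives $g_\beta\in G_S^{\sco}(\Q)\cap\cK_S\psi_\infty(\beta)^{-1}$, where $\psi_\infty(\beta)$ is placed at $p$. Put $g=(\beta^{-1},g_\beta)$.

Given $n$, choose $\beta_n\in M^{\sco}(\Q)$ very close to $\beta$ at $p$ and to $1$ in the finite adeles away from $p$. Since $\psi_n(\beta)\to\psi_\infty(\beta)$, we have $g\Phi_n(\beta_n)\in\Lambda$ for almost all $n$. So if $g\Lambda'g^{-1}\subset\Lambda$, the map $X'\to X$ induced by $g$ lifts to the map $W_n'\to W_n$ induced by $\beta_n^{-1}$. Its first component sends $[\beta x_0]\in T'$ to $t_0$.

As $\beta$ runs through finitely many cosets $\Lambda_T\beta_i$, the elements $g$ stay in a compact subset of $G'^{\,\sco}(\Af)$. So one level $\Lambda'$ serves for all of them.
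\end{proof}

\subsection{Curves through many exceptional fibres}\label{curves}
Let $H$ be a very ample multiple of $\omega_S$ with two sections $\sigma_1,\sigma_2$ which vanish on the pullback of $Z$ and generate a thin ideal on $\tilde S^*$. We allow $Z$ to be empty. Fix a finite map $\tau_0:T^*\to\Pp^r$, given by sections of a multiple of $\omega_T$ and \'etale at $t_0$. The construction depends on a large integer $e$. \emph{The constants denoted by $c$ do not depend on $e$ or $n$.} The constants $c_v$ and those in $O(\cdot)$ may depend on $e$, but not on $n$.

Choose $\binom{e-1+r}{r}$ points of $\mathcal T$, including $t_0$, at which $\tau_0$ is \'etale and whose images impose independent conditions on forms of degree $e-1$. The ideal of these images is then generated in degree $e$. Let $P_1,\dots,P_r$ be general forms of degree $e$ in this ideal, and $P_0$ a general form of degree $e$. Take $X'$ from Lemma \ref{points}, and call the points of $T'$ above the chosen ones \emph{marked}. The finite map
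\[
\tau=(P_0:\dots:P_r)\circ\tau_0:T'^*\longrightarrow\Pp^r
\]
is \'etale at the marked points and sends them to $(1:0:\dots:0)$. Their number is $\delta\deg\tau$, where $\delta\geq1/(r!\deg\tau_0)$. It is essential that this lower bound does not depend on $e$.

Let $z_i$ be the pullback of $P_i/P_0$, and put $z=z_1$, $\lambda=(z_2/z_1,\dots,z_r/z_1)$ and $\Bbbk=\Qbar(\lambda)$. Let $F=\tau^*\mathcal O(1)$, with the standard metric, and $D_n=F^r\cdot W_n'$. Blowing up a point above a marked point gives a $\Bbbk$-rational place of $\Qbar(W_n')$. So the general fibre of $\lambda$ on $W_n'$ is an irreducible curve. We let $\cC_n$ be the smooth completion of the fibre over a sufficiently general torsion point $\zeta_n\in\mathbb G_m^{r-1}$. The function $z$ has degree $D_n$ on $\cC_n$.

We now say what ``sufficiently general'' means. Let $L$ be semiample. Apply (I3) to $L+mF$ and let $m\to\infty$, using $[F^{r+1}]_{W_n'}=0$. We find that, outside a proper closed subset of $W_n'$, every point $w$ with $\tau(w)$ torsion satisfies
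\begin{equation}\label{torsion}
h_L(w)\geq[L\,F^r]_{W_n'}/D_n-1.
\end{equation}
There are only countably many $L$ and countably many subvarieties of $X'$. So we can choose the $\zeta_n$ such that $(\cC_n)$ is generic in $X'$ and, for each $L$ and all large $n$, $\cC_n$ is not contained in the above closed subset.

For divisors over $X'$ put
\[
\pr{L}{L'}=\lim_n\frac{[L\,L']_{\cC_n}}{D_nh_n}.
\]
Let $C$ be the smooth projective curve over $\Bbbk$ with function field $\Qbar(T')$, and let $\mathcal X=C\times S'^*_\Bbbk$. The marked points give $\Bbbk$-points of $C$ at which $z$ has simple zeros. On $C$ we identify $F$ with the divisor of zeros of $z$.

\begin{lem}\label{pairing}
The pairing is finite and independent of the metrics. It descends to divisors over the $\Bbbk$-variety $\mathcal X$, and has the following properties.
\begin{enumerate}
\item[(a)] $\pr{L}{D}\geq0$ if $L$ is nef and $D\succeq0$.
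\item[(b)] $\pr{D}{D'}=0$ if $D$ and $D'$ are effective and disjoint.
\item[(c)] $\pr{F}{L}=\nu(L)$. Moreover $\pr{F}{D}=0$ if $D$ is vertical over $C$ or exceptional over $\mathcal X$.
\item[(d)] $\pr{F}{H}\leq c$, $\pr{H}{H}\leq c/e$ and $H\cdot\cC_n\leq cD_n/e$.
\end{enumerate}
\end{lem}
\begin{proof}
The curve $\cC_n$ is cut out of $W_n'$ by $r-1$ hyperplanes of height zero. So, for semiample $L$ and $L'$, (I2) gives
\[
[L\,L']_{\cC_n}\leq[L\,L'F^{r-1}]_{W_n'}+O(D_n),\qquad L\cdot\cC_n\leq L\cdot F^{r-1}\cdot W_n'.
\]
The class of $F$ is $e$ times a fixed multiple of $\omega_T$. With Lemma \ref{wn}(3), this yields finiteness, independence of the metrics, (d), and $\pr{F}{L}\leq\nu(L)$. For the opposite inequality, apply (I2) to the divisor $z=\xi$, where $\xi$ is a general root of unity, and use \eqref{torsion}. By linearity, $\pr{F}{L}=\nu(L)$ for all $L$.

Property (a) for semiample $L$ follows from (I2) and the genericity of $(\cC_n)$. Pullbacks by $\lambda$ are in the kernel of the pairing, since $\zeta_n$ has height zero. By (a), so is every divisor supported on such a pullback. So the pairing descends to $\mathcal X$. There (a) holds for ample $L$ by spreading out, and for nef $L$ by passing to the limit.

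For (b), extend $D$ and $D'$ to effective Cartier divisors on a projective model over a ring of integers. Blow up their intersection and subtract the exceptional divisor from both. This makes them disjoint without changing them over $\Bbbk$. If we choose Green functions with disjoint supports, their product on $\cC_n$ is zero.

It remains to prove the second part of (c). For vertical $D$ it follows from (a) and $\pr{F}{F}=0$. A prime divisor which is exceptional over $\mathcal X$ is exceptional over $X'^*$, so it is bounded by $E_\fz$ for a thin $\fz$. Then Proposition \ref{generic} applies.
\end{proof}

\subsection{An upper bound for the self-intersection}
Consider the subscheme of $\mathcal X$ which is the union, over the marked points $a$, of
\[
\{a\}\times\{\pi_a^*\sigma_1=\pi_a^*\sigma_2=0\}.
\]
Let $\widetilde{\mathcal X}$ be a smooth projective model dominating its blow-up, and let $E$ be the divisor it defines. Then $F-E$ is effective, and $H-E+mF$ is nef for large $m$.

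\begin{lem}\label{restrict}
Let $Y$ be a prime divisor on $\widetilde{\mathcal X}$ which dominates $C$. Let $L$ be a divisor on $\widetilde{\mathcal X}$ such that $L|_Y$ is big and $L+kF$ is nef for some $k$. Then $\pr{Y}{L}\geq0$.
\end{lem}
\begin{proof}
Adding a small ample divisor and scaling, we may assume that $L$ is integral and $L+kF$ is ample, with $k$ a positive integer. Fix $R$ such that $R$ and $R\pm Y$ are very ample. For large $m$, choose a non-zero section $u$ of $mL|_Y$, and sections $\varphi_1,\varphi_2$ of $mkF$ with no common zero. The products $u\varphi_i$ lift to sections $u_i$ of $m(L+kF)$ on $\widetilde{\mathcal X}$.

Let $y$ be an equation of $Y$. The ideals $(y,u_1,u_2)$ and $(y,u_1)$ are thin, and define divisors $E_1\leq E_2\leq Y$. The divisor $m(L+kF)+R-E_1$ is semiample.

The effective divisors $Y-E_2$ and $\dv u_1-E_2$ are disjoint. We check that the same holds for $Y-E_2$ and $\dv\varphi_1-(E_2-E_1)$. Let $\tilde u$ be a local lift of $u$, and $\varepsilon_i$ a local equation of $E_i$. Then $(y,\tilde u)=(\varepsilon_1)$, so $\tilde u/\varepsilon_1$ is a unit modulo $y/\varepsilon_1$. Hence $(\varepsilon_2)=(y,\tilde u\varphi_1)=\varepsilon_1\cdot(y/\varepsilon_1,\varphi_1)$, as required.

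Subtracting the two resulting cases of (b) gives $\pr{Y-E_2}{mL-E_1}=0$. By (c) we have $\pr{E_2}{F}=0$. So (a) yields
\[
m\pr{Y}{L}=\pr{Y}{E_1}+\pr{E_2}{m(L+kF)-E_1}\geq-\pr{R}{E_1}-\pr{R}{E_2}\geq-2\pr{R}{Y}.
\]
Now let $m\to\infty$.
\end{proof}

\begin{prop}\label{upper}
We have $-\pr{E}{E}\leq c\,e^{-1/6}$.
\end{prop}
\begin{proof}
Let $d=\dim S$. We may assume that $d\geq2$, since otherwise $E=0$. For integers $b_1,b_2\geq1$ put
\[
M_1=\frac{d^2}{b_1^2}F+b_1H,\qquad M_2=\frac{d}{b_2}F+b_2H,\qquad L_i=M_i-E.
\]
Each $L_i$ is a nef divisor minus a multiple of $F$, and $F^2=0$. By Siu's criterion \cite[Theorem 2.2.15]{Laz}, $L_i$ is big on any subvariety on which its top self-intersection is positive. Since $E$ maps to a set of dimension at most $d-2$ in $S'^*$, the class $E\cdot H^{d-1}$ is numerically trivial.

We first show that $L_1$ is big. We have
\[
(b_1H)^{d+1}-(b_1H-E)^{d+1}=\sum_{i=0}^dE\,(b_1H)^{d-i}\big((b_1-1)H+(H-E)\big)^i.
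\]
The number $E\,H^{d-l}(H-E)^l$ vanishes for $l\leq1$. For every $l$ it is at most $F\,H^d$, because $F-E$ is effective and vertical while $H$ and $H-E$ are nef on the fibres. So the $i$-th summand is at most $\binom i2b_1^{d-2}F\,H^d$. The term in $F$ contributes $(d+1)d^2b_1^{d-2}F\,H^d$ to $L_1^{d+1}$. Hence $L_1^{d+1}>0$.

Next let $Y$ be a prime divisor on $\widetilde{\mathcal X}$. We claim that $\pr{Y}{L_2}\geq0$. If $Y$ is vertical or exceptional, this follows from (a) and (c). Otherwise $F\,H^{d-1}Y>0$, and we repeat the computation on $Y$. The number $E\,H^{d-1-l}(H-E)^lY$ vanishes for $l=0$ and is always at most $F\,H^{d-1}Y$. So the $i$-th summand, for $0\leq i\leq d-1$, is at most $i\,b_2^{d-2}F\,H^{d-1}Y$. The term in $F$ contributes $d^2b_2^{d-2}F\,H^{d-1}Y$. Hence $L_2|_Y$ is big, and Lemma \ref{restrict} proves the claim.

Since $L_1\succeq0$, we obtain $\pr{L_1}{L_2}\geq0$. By (a) and (d),
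\[
-\pr{E}{E}\leq\pr{M_1}{M_2}\leq c\Big(\frac{b_2}{b_1^2}+\frac{b_1}{b_2}+\frac{b_1b_2}{e}\Big).
\]
Take $b_1=q^2$ and $b_2=q^3$, with $q=\lfloor e^{1/6}\rfloor$.
\end{proof}

\subsection{A lower bound for the self-intersection}
Call a point of $\cC_n$ marked if it lies above a marked point of $T'$. There are $\delta D_n$ such points. We need an Eisenstein-type bound for the branches of $\cC_n$ through them.

\begin{lem}\label{discs}
Fix finitely many morphisms from $X'^*$ to projective spaces. For almost all $n$ there are radii $0<\varrho_v\leq1$, equal to $1$ for all but finitely many $v$, with
\[
\sum_v\log(1/\varrho_v)\leq c\,h_n+O(1)
\]
and the following property. At each marked point of $\cC_n$, the function $z$ has an analytic inverse on the disc $|z|_v<\varrho_v$. On this disc each of the given morphisms is expressed, in a standard affine chart, by power series bounded by $\exp(c_v)$.
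\end{lem}
\begin{proof}
Put $N=N(s_n)$, so that $\log N\leq c\,h_n$ by Proposition \ref{height}. We first show that $\cB[N]$ splits over polydiscs around $t_0$ whose radii satisfy the stated bound. This step does not involve $e$. At an archimedean place any fixed polydisc will do.

At a finite place, use finitely many charts of $\cB$ with \'etale coordinates. Around points of the fibre over $t_0$, addition is given by power series with radius at least $\exp(-c_v)$ and Lipschitz constant at most $\exp(c_v)$. Multiplication by $N$ is a composite of $O(\log 2N)$ additions. So around an $N$-torsion point it is given by power series bounded by $1$ on a polydisc of radius $(2N)^{-c_v}$. Its differential along the fibre is $N$ times the differential of a translation. By the implicit function theorem, the torsion point extends to a section of $\cB[N]$ over the polydisc of radius $|N|_v^2(2N)^{-c_v}$. These radii satisfy the bound.

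Now let $a\in T'$ be marked. The local inverse of $\tau$ at $a$ is a fixed algebraic map, and $|z_i|_v=|z|_v$ on $\cC_n$. So, after shrinking by $\exp(-c_v)$, the $z$-disc maps to $T'$, and then by $\pi_a$ into the above polydisc. The cover of $T$ which parametrises subgroups of order $N$ splits there. The variety $W_n$ is \'etale of bounded degree over that cover, because $\Phi_n$ maps the stabiliser in $\Lambda_T$ of the subgroup into a fixed arithmetic group. By Lemma \ref{points}, $W_n'\to W_n$ also has bounded degree. An \'etale cover of a disc of bounded degree splits after shrinking by $\exp(-c_v)$ \cite{DR,Lut}. This gives the inverse of $z$.

We next bound $j\circ\pi_a$ on the disc. At archimedean places, holomorphic discs in $\cA$ are equicontinuous as maps to $\cA^*$ \cite{Bor}. At finite places, choose sections $u_i$ generating a power $\omega^k$ on the minimal compactification of level one over $\Z$ \cite[V.2]{FC}. For the norms given by semiabelian models we have $\max\|u_i\|=1$ at every point. An isogeny of degree $N$ changes the norm on $\omega$ by a factor between $|N|_v^g$ and $1$. Pull the $u_i$ back by the isogeny, and divide them by a fixed generator of $\omega_T^k$ near $t_0$. We obtain analytic functions on the disc whose largest absolute value lies everywhere between $|N|_v^{gk}\exp(-c_v)$ and $\exp(c_v)$. After shrinking by $|N|_v^{gk}\exp(-2c_v)$, one of them dominates the others throughout the disc.

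Finally, via $\pi_a$, the variety $X'^*$ is finite over the product of $T^*$ with this compactification. So the disc lies in one of finitely many affine charts of $X'^*$, with coordinates bounded by $\exp(c_v)$. The Schwarz lemma and a last shrinking by $\exp(-c_v)$ complete the proof.
\end{proof}

\begin{prop}\label{special}
We have $\lim h_Z(s_n)/h_n=0$ and $\nu(\omega_S)=1$.
\end{prop}
\begin{proof}
Let $w\in\cC_n$ lie above the marked point $a$. By Lemmas \ref{points} and \ref{wn}(1), $\pi_a(w)$ maps to a conjugate of $s_n$ over $K$. Complete $\sigma_1,\sigma_2$ to a basis $(\sigma_i)$ of sections of $H$, and put
\[
g_{v,w}=\log\frac{\max_i|\sigma_i(\pi_aw)|_v}{\max(|\sigma_1(\pi_aw)|_v,|\sigma_2(\pi_aw)|_v)}\geq0 .
\]
By genericity these numbers are finite for large $n$. We have
\[
h_Z(s_n)-O(1)\leq\sum_vg_{v,w}\leq c\,h_n .
\]
We extend $E$ over $\Qbar$ by blowing up the same union of subschemes in $X'^*$. It does not meet $\cC_n$, so it has degree zero there.

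Put $r_{v,w}=\varrho_v\exp(-g_{v,w})$. Let $\Delta$ be the sum of the marked points of $\cC_n$. Give it the Green function equal to $\log(r_{v,w}/|z|_v)$ on the disc $|z|_v<r_{v,w}$ around each $w$, and to zero elsewhere. These discs are disjoint, and the curvature of $\Delta$ is the sum of the canonical probability measures on their boundaries. Hence, on $\cC_n$,
\[
[\Delta\,F]=0,\qquad-[\Delta^2]=\sum_w\sum_v\log(1/r_{v,w})\leq\delta D_n\big(c\,h_n+O(1)\big).
\]

By Lemma \ref{discs} and the Schwarz lemma, the Green function of $E$ is at least $g_{v,w}-c_v$ on the disc around $w$, hence also on its boundary. Integrating against the curvature of $\Delta$ gives
\[
[\Delta\,E]\geq\delta D_n\big(h_Z(s_n)-O(1)\big).
\]
Write $H=m\omega_S$. By Lemma \ref{discs}, the metric of $H$ has a potential bounded by $c_v$ on each disc. So Jensen's formula gives
\[
[\Delta\,H]=\sum_w\big(h_H(w)+O(1)\big)=\delta D_n\big(m\,h_n+O(1)\big).
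\]

Put $k_n=(H\cdot\cC_n)/D_n\leq c/e$. The divisors $\Delta-\delta F$, $E$ and $H-k_nF$ have degree zero on $\cC_n$. We have $[(\Delta-\delta F)^2]=[\Delta^2]$ and $-[(H-k_nF)^2]\leq2k_n[F\,H]$. By (I4), we may apply the Cauchy--Schwarz inequality to $\Delta-\delta F$ and each of the other two. Pass to the limit in $n$, using $\pr{F}{E}=0$ and $\pr{F}{H}=m\,\nu(\omega_S)$. We find
\[
\delta\,\Big(\lim_n\frac{h_Z(s_n)}{h_n}\Big)^2\leq-c\,\pr{E}{E},\qquad
\delta\,\big(1-\nu(\omega_S)\big)^2\leq\frac ce .
\]
The number $\delta$ is bounded below independently of $e$. So the result follows from Proposition \ref{upper} on letting $e\to\infty$.
\end{proof}

\subsection{Proof of Theorems \ref{gcd} and \ref{north}}\label{proofs}
A thin ideal on $\tilde S^*$ contains the pullback of a thin ideal on $S^*$ defined over $K$. So Theorem \ref{gcd} for $S$ also bounds heights relative to thin ideals on $\tilde S^*$.

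\begin{proof}[Proof of Theorem \ref{gcd}]
We use induction on $\dim S$. If the theorem fails, there is a generic sequence with $h_Z(s_n)>\epsilon h_n$. In the bounded case this contradicts Proposition \ref{generic} if $r=0$, and Proposition \ref{special} if $r\geq1$.

In the unbounded case, take $\tilde S=Y_1\times P$ and $(g_k)$ from Lemma \ref{sym}(2), and write $y_n=(y_n',y_n'')$. Heights are Galois invariant. So Proposition \ref{spread}(1) gives a thin ideal $\fz'$ on $P^*$ with
\[
\lim h_Z(s_n)/h_n\leq\lim h_{E_{\fz'}}(y_n'')/h_n .
\]
If $P$ is a point, the right hand side is zero. Otherwise, by Lemma \ref{slices}, the points $(y_1',y_n'')$ give a sequence in $\Sigma$ of height $O(h_n)$, generic in a subvariety of smaller dimension. So the right hand side is zero by induction, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{north}]
Suppose that the values $\Psi(s_n)$ are distinct and of bounded height. We may assume that $(s_n)$ is generic in an irreducible subvariety $S$, and that $\dim S$ is minimal among all such sequences. By Lemma \ref{slices}, $\Psi$ is then non-constant along every factor of $\tilde S$. The same holds for a quotient $f$ of two general linear forms in the coordinates of $\Psi$, and the values $f(s_n)$ have bounded height.

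In the unbounded case, Lemma \ref{sym}(2) and Proposition \ref{spread}(2) show that the $Y_1$-coordinate of $y_n$ has bounded height for almost all $n$. By Lemma \ref{slices} and Proposition \ref{height} it then takes finitely many values, contradicting genericity.

In the bounded case we have $\nu(\omega_S)=1$; this is clear if $r=0$. So $\nu(L_f)>0$ by Proposition \ref{generic}. If $r=0$, this is already a contradiction. Let $r\geq1$, fix $e$, and fix a marked point $a$ above $t_0$. For a divisor $L$ over $\tilde S$, let $\nu_0(L)$ be the limit of the mean of $h_L/h_n$ over the points of $W_n'$ above $a$. These points map to conjugates of $s_n$. So $\nu_0(L_f)=0$ and $\nu_0(\omega_S)=1$, and Theorem \ref{gcd} gives $\nu_0(E_\fz)=0$ for thin $\fz$.

If $L$ is semiample, then
\begin{equation}\label{semi}
\nu_0(L)\leq\deg\tau\cdot\pr{a}{L}\leq\pr{F}{L}=\nu(L).
\end{equation}
The first inequality is (I2). The second holds because $(1+\eta)F-\deg\tau\cdot a$ is ample on $C$ for every $\eta>0$.

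Write $f=u_1/u_2$, with sections $u_i$ of $m\omega_S$ on the normal variety $\tilde S^*$. Put $\fa=(u_1,u_2)$ and $\fb=((u_1):\fa)$. Then $\fa\fb=u_1\fz$ with $\fz$ thin. For large $m'$ the divisor $L'=m'\omega_S-E_\fb$ is semiample, and
\[
L_f+L'\sim m'\omega_S-E_\fz .
\]
Both $\nu_0$ and $\nu$ take the value $m'$ on the right hand side. So \eqref{semi} is an equality for both $L_f$ and $L'$. Hence $\nu(L_f)=\nu_0(L_f)=0$, a contradiction.
\end{proof}

\section{Semiabelian varieties and Baldi's conjecture}\label{last}
As in the work of Poonen \cite{Poo}, we remove $\Gamma$ by taking differences of conjugate points.

\begin{proof}[Proof of Theorem \ref{bp}]
Suppose that the points $a_n=\Psi(s_n)\in\Gamma_\epsilon$ are distinct. As above, we may assume that $(s_n)$ is generic in $S$ and that $\Psi$ is non-constant along every factor of $\tilde S$. Choose $K$ such that all the data are defined over $K$ and every element of $\Gamma$ has a multiple in $A(K)$.

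For $\sigma\in\Gal(\Qbar/K)$ and $\gamma\in\Gamma$, the point $\gamma-\sigma\gamma$ is torsion. So the points $a_n-\sigma a_n=\Psi(s_n)-\Psi(\sigma s_n)$ have bounded height. The product map from $\cA\times\cA$ to the moduli space in dimension $2g$ is injective, hence an immersion on each piece of a finite stratification. The variety $B^2$ satisfies the Mumford--Tate conjecture. By Theorem \ref{north}, these differences therefore form a finite set, and $[K(a_n):K]$ is bounded.

On the other hand $[K(s_n):K]\to\infty$, by the isogeny theorem \cite{MW}. So we can choose $\sigma_n\in\Gal(\Qbar/K(a_n))$ such that each subvariety of $S\times S$ of dimension at most $\dim S$ contains only finitely many of the pairs $(s_n,\sigma_ns_n)$. By Theorem \ref{apz}, a subsequence of these pairs is generic in a weakly special subvariety $S_2$ with $\dim S_2>\dim S$. This subvariety dominates both copies of $S$, and $\Psi(s)=\Psi(s')$ at its general point $(s,s')$.

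The fibres of the first projection of $S_2$ are uniformised by orbits of a non-trivial normal subgroup of its monodromy group. The second projection maps this subgroup onto a non-trivial normal subgroup of $G_S$. So $\Psi$ is constant along a factor of $\tilde S$, a contradiction.
\end{proof}

The conjecture proposed in \cite{Bal} concerns an irreducible subvariety $X\subset\cA\times A$, with $A$ an abelian variety, in which $X\cap(\Sigma\times\Gamma_\epsilon)$ is Zariski dense for every $\epsilon>0$. It predicts that $X$ is the product of a weakly special subvariety and a coset. Suppose that the quotient of $X$ by its stabiliser in $A$ maps birationally onto its image in $\cA$. This quotient is then the closure of a graph, so Theorems \ref{bp} and \ref{apz} give the prediction under the Mumford--Tate conjecture for $B$. Density for a single, arbitrarily large, $\epsilon$ is enough.

We do not prove the conjecture for general $X$. If $X$ has degree greater than one over its image in $\cA$, the Galois conjugates of a point of $X$ may occupy only some of the sheets, whereas \eqref{semi} controls only the mean over all of them.

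\end{document}
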